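\documentclass[11pt, letterpaper, reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{warning}{Warning}
\newcommand{\R}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbD}{\mathbb D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\lt}{\mathsf t}
\newcommand{\lx}{\mathsf x}
\newcommand{\Hyd}{\mathsf H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bv}{\mathbf v}
\newcommand{\Rh}{R_{\mathrm h}}
\renewcommand{\Re}{\operatorname{Re}}
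\renewcommand{\Im}{\operatorname{Im}}

\title[The non-relativistic limit on a Kerr black hole]{The non-relativistic limit of the Klein--Gordon equation on a Kerr black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe massive scalar waves on an exact subextremal Kerr exterior when the speed of light is large, with no symmetry assumption on the waves. On bounded time intervals they are approximated by solutions of the Schr\"odinger equation of the hydrogen atom. For long times, superradiance takes over. We find \emph{all} exponentially growing modes, show that they correspond exactly to the co-rotating bound states of hydrogen, and prove the formulas for their frequencies and growth rates that go back to Detweiler. Every finite energy solution is a finite sum of these modes, up to a remainder with arbitrarily small exponential rate. In particular, the optimal growth rate of the equation is $(1+o(1))\,a(M\mu)^9/48M^2$ as $M\mu\to0$, and it is attained by the $2p$ state. One ingredient, valid for every mass $\mu$, is an extension of Whiting's mode stability theorem: the frequency of a growing mode satisfies $|\omega|<2\mu$.
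\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the Klein--Gordon equation outside a rotating black hole, when the speed of light $c$ is large. Hassell, Jia, Sussman and Vasy \cite{HJSV1,HJSV2} proved that, on a wide class of spacetimes, gravity survives the limit $c\to\infty$ as a Newtonian potential. Black holes lie outside that class. To apply the theory to Kerr, they replace the metric near the hole by one without a horizon, and they turn off the field at late times \cite[\S2.4]{HJSV2}. Here we keep the Kerr metric as it is. The resulting system is known to physicists as the \emph{gravitational atom}.

Choose units in which $\hbar$, the mass of the particle, and $GM$ all equal $1$, where $M$ is the mass of the black hole. We write $(\lt,\lx)$ for the laboratory coordinates and $\rho=|\lx|$. The metric is independent of $c$ in the variables
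\begin{equation}\label{eq:units}
t=c^3\lt,\qquad x=c^2\lx,
\end{equation}
and in these variables the equation is $(\square-\mu^2)u=0$ with $\mu=1/c$. Fix the dimensionless spin $a\in[0,1)$, let $(r,\theta,\phi)$ be the polar coordinates of $x\in\R^3$, and put
\[
b=\sqrt{1-a^2},\quad r_\pm=1\pm b,\quad D=(r-r_+)(r-r_-),\quad \Sigma=r^2+a^2\cos^2\theta .
\]
In Boyer--Lindquist coordinates, with $\triangle_{\bbS}\geq0$ the Laplacian of the unit sphere,
\begin{equation}\label{eq:BL}
\Sigma\,\square=\pa_rD\pa_r-\triangle_{\bbS}-(\Sigma+2r)\pa_t^2-D^{-1}(2r\pa_t+a\pa_\phi)^2 .
\end{equation}
Our $t$ and $\phi$ will be the following modifications of these coordinates:
\[
t=t_{\mathrm{BL}}+2r_+L,\qquad \phi=\phi_{\mathrm{BL}}+aL,\qquad L=\frac1{2b}\log\frac{r-r_+}{r-r_-},\qquad L'=\frac1D .
\]
They are regular at the future event horizon $r=r_+$. In them, the operator $P=r^{-2}\Sigma(\square-\mu^2)$ is
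\begin{equation}\label{eq:P}
P=r^{-2}\big(A+Z\pa_t-W\pa_t^2-\mu^2\Sigma\big),
\end{equation}
where
\begin{itemize}
\item $A=\pa_rD\pa_r+2a\pa_\phi\pa_r-\triangle_{\bbS}$,
\item $Z=4r_+\pa_r-4a(r-r_-)^{-1}\pa_\phi$,
\item $W=\Sigma+2r+4(r+r_+)/(r-r_-)>0$.
\end{itemize}
The spatial domain is $X=\{r\geq r_+\}$. In laboratory coordinates it is $X_c=\{\rho\geq r_+/c^2\}$. The level sets of $t$ are spacelike, and the forward Cauchy problem needs no boundary condition.

Let $\Hyd=\frac12\triangle-1/\rho$ be the Hamiltonian of the hydrogen atom on $L^2(\R^3_{\lx})$, with $\triangle\geq 0$. Let
\[
\Psi_{2p}=(64\pi)^{-1/2}\rho\, e^{-\rho/2}\sin\theta\,e^{i\phi}
\]
be its normalized eigenfunction with quantum numbers $(n,\ell,m)=(2,1,1)$. The simplest form of our results is the following.

\begin{theorem}\label{thm:simplest}
Let $\varphi,\psi\in\mathcal S(\R^3)$ and $\varphi_\pm=(\varphi\mp i\psi)/2$. Let $u$ solve
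\[
Pu=0\ \text{ on }[0,\infty)_{\lt}\times X_c,\qquad u|_{\lt=0}=\varphi(\lx),\qquad \pa_{\lt}u|_{\lt=0}=c^2\psi(\lx).
\]
\begin{enumerate}[label=(\alph*)]
\item Let $0\leq a<1$. Let $v_\pm$ solve $(\pm i\pa_{\lt}+\Hyd)v_\pm=0$ with $v_\pm(0)=\varphi_\pm$, and put $v=e^{-ic^2\lt}v_-+e^{ic^2\lt}v_+$. Then, for every $\varepsilon>0$,
\[
\|e^{-\lt}(u-v)\|_{L^2([0,\infty)\times X_c)}=O(c^{-1+\varepsilon})\qquad\text{as }c\to\infty .
\]
\item Let $0<a<1$. For each $c\geq c_0(a)$ there are numbers $E_c,\Gamma_c>0$ and a function $\Psi_c$, all independent of the data, and there are $\alpha_\pm(c)\in\mathbb C$, such that
\[
u=e^{\Gamma_c\lt}\big(\alpha_-e^{-iE_c\lt}\Psi_c+\alpha_+e^{iE_c\lt}\,\overline{\Psi_c}\big)+O_{H^1(X_c)}\big(e^{\Gamma_c\lt/2}\big)\qquad\text{as }\lt\to\infty .
\]
As $c\to\infty$, we have $\|\Psi_c-\Psi_{2p}\|_{L^2(X_c)}\to0$ and
\begin{gather*}
E_c=c^2-\frac18+O(c^{-2}),\qquad \Gamma_c=\frac{a+o(1)}{48\,c^6},\\
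\alpha_-\to\int\varphi_-\overline{\Psi_{2p}}\dd\lx,\qquad \alpha_+\to\int\varphi_+\Psi_{2p}\dd\lx .
\end{gather*}
\end{enumerate}
\end{theorem}

Thus the horizon leaves no trace in the limiting equation: there is neither a point interaction nor absorption at the origin. Nevertheless it decides the late-time behavior for every large finite $c$. In particular, no global estimate with polynomial weights, such as \cite[Thm.\ 2.3]{HJSV2}, can hold on a rotating Kerr exterior. Theorems \ref{thm:uniform}--\ref{thm:expansion} below are the full versions of our results.

\begin{warning}
The constant in the remainder of (b) depends on $c$. We do not prove an approximation that is uniform in $c$ through all the intermediate times $1\ll\lt\lesssim c^6$. Nor do we claim that the rate in (a) is optimal.
\end{warning}

\subsection{Literature review}\label{subsec:literature}

Three lines of earlier work meet here.
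\begin{itemize}
\item \emph{The non-relativistic limit.} For static problems without horizons, convergence of bound states is due to Veseli\'c \cite{Ves}, and convergence of the evolution to Schoene \cite{Sch} and Cirincione--Chernoff \cite{CC}. Time-dependent, asymptotically Minkowski metrics are the subject of \cite{HJSV1,HJSV2}. See \cite{Pac} for the limit in algebraic quantum field theory.

\item \emph{The gravitational atom in physics.} The instability of massive fields on Kerr was predicted by Damour--Deruelle--Ruffini \cite{DDR}, Zouros--Eardley \cite{ZE} and Detweiler \cite{Det}. Detweiler computed the growth rates for small $\mu$ by formal matched asymptotics. His $2p$ rate has the constant $1/24$, whereas later computations give $1/48$. The fine and hyperfine structure was computed by Baumann, Chia and Porto \cite{BCP}. The formulas that we prove are those collected in \cite[(2.28)--(2.34)]{BCSH}, for $\ell\geq1$. Dolan \cite{Dol} studied the modes numerically. These formulas underlie the use of black hole spins to constrain light bosons \cite{AD}.

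\item \emph{Rigorous work on Kerr.} For $\mu=0$, Whiting \cite{Whi} excluded growing modes and Shlapentokh-Rothman \cite{SR2} excluded real modes. Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRSR} then proved boundedness and integrated decay for all $a<1$; we use their theorem as a black box. Petersen and Vasy \cite{PV} recently recast Whiting's transform as the Fourier transform of a dual mode, and we adopt that viewpoint. For $\mu>0$, Beyer \cite{Bey} excluded growing modes of azimuthal number $m$ when $\mu$ is large compared with $a|m|$. The closest predecessor of this paper is \cite{SR1}, in which Shlapentokh-Rothman gave the first construction of growing modes. He perturbs real modes of frequency $am/2r_+$, which is far from our regime of fixed $a$ and $\mu\to0$.
\end{itemize}
We know of no earlier proof of the non-relativistic limit on a rotating black hole or of Detweiler's formula. Nor do we know of an earlier determination of the whole unstable spectrum, or of the optimal growth rate, at any mass for which the equation on Kerr is unstable. Note that the formal computations look for modes near the hydrogen levels. They do not address whether faster growth occurs elsewhere.

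\subsection{Gravitational units}

In \cite{HJSV2} two length scales matter: the laboratory scale $\rho\sim1$ and the Compton scale $\rho\sim c^{-1}$. A black hole adds a third, $\rho\sim c^{-2}$, which is resolved by the units \eqref{eq:units}. On that scale the mass term $\mu^2=c^{-2}$ is small and the curvature is of order one. The model problem is therefore the \emph{massless} wave equation on Kerr. In gravitational units, the Compton length is $\mu^{-1}$ and the Bohr radius is $\mu^{-2}$. A unit of laboratory time is $\mu^{-3}$, and the instability takes time $\mu^{-9}$.

\begin{example}
For a black hole of ten solar masses and a boson of rest energy $10^{-12}\,\mathrm{eV}$, one has $\mu\approx0.075$. The unit of laboratory time is then about a tenth of a second. The leading term of $\Gamma_c$ corresponds to an $e$-folding time of about $1/a$ years.
\end{example}

\subsection{Challenges in the presence of an ergoregion}

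When $a>0$ the conserved energy is indefinite, so there is no self-adjoint Hamiltonian. The standard energy estimate permits growth like $e^{Ct}=e^{Cc^3\lt}$. Treating $\mu^2$ as a perturbation of the massless equation improves this only to $e^{Cc^2\lt}$. Part (a) requires $e^{C\lt}$.

For part (b), it is not enough to analyze each separated equation as $\mu\to0$. A single $c_0$ has to work for all quantum numbers. Arbitrarily high frequencies are superradiant once $m$ is large, and the hydrogen levels accumulate at the edge of the continuous spectrum as $n\to\infty$.

\section{Main theorems and summary of methods}\label{sec:main}

We work in gravitational units until \S\ref{subsec:bounded}. Let $\|\cdot\|$ be the norm of $L^2(X,\mathrm dx)$, and set
\begin{gather*}
P_\mu(\sigma)=e^{i\sigma t}Pe^{-i\sigma t}=r^{-2}(A-i\sigma Z+\sigma^2W-\mu^2\Sigma):\cX\to L^2(X),\\
\cX=\{u\in H^1(X):r^{-2}Au\in L^2(X)\}.
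\end{gather*}
A \emph{growing mode} of frequency $\omega$, where $\Im\omega>0$, is a nonzero $\Psi\in H^1(X)$ with $P_\mu(\omega)\Psi=0$. Its complex conjugate is a growing mode of frequency $-\bar\omega$. All constants may depend on $a$.

\subsection{Main results}

The first theorem says that, at distance $\mu^3$ from the real axis, the resolvent behaves as though the energy were positive.

\begin{theorem}\label{thm:uniform}
Let $0\leq a<1$. There are $\mu_0,C>0$ such that, if $0<\mu\leq\mu_0$ and $\Im\sigma\geq\mu^3$, then $P_\mu(\sigma)$ is invertible and
\[
\|\nabla u\|+(|\sigma|+\mu)\|u\|\leq\frac C{\Im\sigma}\|P_\mu(\sigma)u\|,\qquad u\in\cX .
\]
\end{theorem}

The second describes the spectrum in the rest of the upper half-plane, where $P_\mu(\sigma)^{-1}$ is meromorphic (Proposition \ref{prop:mero}).

\begin{theorem}\label{thm:modes}
Let $0<a<1$. There are $\mu_0,C>0$, depending only on $a$, with the following property. For $0<\mu\leq\mu_0$ and all integers $n>\ell\geq\max(1,|m|)$, there are $\omega_{n\ell m}\in\mathbb C$ and a nonzero, smooth, exponentially decaying $\Psi_{n\ell m}\in\ker P_\mu(\omega_{n\ell m})$ of azimuthal number $m$, such that:
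\begin{enumerate}[label=(\roman*)]
\item We have $|\omega_{n\ell m}-\mu+\mu^3/2n^2|\leq C\mu^4/n^3$. Moreover $\Im\omega_{n\ell m}>0$ if and only if $m\geq1$.
\item The poles of $P_\mu(\sigma)^{-1}$ in $\Im\sigma>0$ are exactly the $\omega_{n\ell m}$ and $-\bar\omega_{n\ell m}$ with $m\geq1$. They are simple. Every growing mode is a finite linear combination of the corresponding $\Psi_{n\ell m}$, or of their conjugates.
\item For fixed $(n,\ell,m)$, as $\mu\to0$,
\begin{gather}
\Re\omega_{n\ell m}=\mu-\frac{\mu^3}{2n^2}+\Big(\frac{15}{8n}-\frac6{2\ell+1}\Big)\frac{\mu^5}{n^3}+\frac{4am\,\mu^6}{n^3\ell(\ell+1)(2\ell+1)}+o(\mu^6),\label{eq:fine}\\
\Im\omega_{n\ell m}=(1+o(1))\,C_{n\ell}\,(am-2r_+\mu)\,\mu^{4\ell+5}\prod_{j=1}^\ell(j^2b^2+a^2m^2),\label{eq:Detweiler}
\end{gather}
where
\[
C_{n\ell}=\frac{2^{4\ell+1}(n+\ell)!}{n^{2\ell+4}(n-\ell-1)!}\Big(\frac{\ell!}{(2\ell)!\,(2\ell+1)!}\Big)^2,\qquad\text{so that }C_{21}=\frac1{48}.
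\]
\item We have $\Im\omega_{n\ell m}<\frac12\Im\omega_{211}$ whenever $(n,\ell,m)\neq(2,1,1)$.
\end{enumerate}
\end{theorem}

The third theorem needs no smallness of $\mu$. It shows that modes account for all exponential growth. A \emph{finite energy solution} is one with data in $H^1(X)\times L^2(X)$.

\begin{theorem}\label{thm:expansion}
Let $0\leq a<1$ and $\mu>0$. Every growing mode has frequency $|\omega|<2\mu$. For each $\varepsilon>0$, only finitely many of these frequencies satisfy $\Im\omega\geq\varepsilon$, and every finite energy solution of $Pu=0$ has the form
\[
u=\sum_{\Im\omega\geq\varepsilon}\ \sum_{0\leq j<j_\omega}t^je^{-i\omega t}u_{\omega,j}+\tilde u,\qquad \|\tilde u(t)\|_{H^1}+\|\pa_t\tilde u(t)\|=O(e^{\varepsilon t}).
\]
Here $u_{\omega,j}\in\cX$, and $j_\omega$ is the order of the pole of $P_\mu(\sigma)^{-1}$ at $\omega$. If $j_\omega=1$, then $P_\mu(\omega)u_{\omega,0}=0$.
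\end{theorem}

For $0<a<1$ and $\mu\leq\mu_0$, it follows that every finite energy solution is $O(e^{t\Im\omega_{211}})$, that this rate is attained, and that $\Im\omega_{211}\sim a\mu^9/48$.

\subsection{Methods}

There are three main arguments.
\begin{enumerate}[label=(\Roman*)]
\item \emph{A massive Whiting transform.} Let $\kappa=(\omega^2-\mu^2)^{1/2}$. We restrict the Fourier transform of a dual mode to the ray through $\kappa$. The transformed equation has a sign when $4\arg\omega\geq3\arg\kappa$. This removes all $|\omega|\geq2\mu$, for all angular parameters at once.
\item \emph{Comparison at a shifted frequency.} We compare $P_\mu(\sigma)$ with the massless operator at frequency $(\sigma^2-\mu^2)^{1/2}$. The difference decays in $r$, so integrated local energy decay can absorb it when $|\sigma|\geq\mu^{9/10}$. At lower frequencies, solutions are so flat near the hole that the negative part of the energy can be absorbed.
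\item \emph{A uniform Bohr rule from monodromy.} On the complex circle $|r-1|=(\ell/\mu)^{1/2}$, the radial equation is within $O(\mu)$ of a system with trivial monodromy, uniformly in all parameters. At a mode, the formal monodromy at infinity can be read off on this circle. This forces the Coulomb parameter to be within $O(\mu)$ of an integer. Modes are then confined to disjoint discs, and we count them by sending $\mu\to0$ separately in each disc.
\end{enumerate}
Monodromy has long been used in formal studies of the radial equation; see \cite{MST,CLMR}. The use of massless Kerr as the model problem at a shrinking black hole has a precedent in Hintz's work on Kerr--de Sitter \cite{Hin}.

\subsection{Open problems}
\begin{itemize}
\item Is there an approximation to $u$ that is uniform in $c$ for $0\leq\lt\lesssim c^6$?
\item Can $2\mu$ be replaced by $\mu$ in Theorem \ref{thm:expansion}? By Theorem \ref{thm:modes}, it can when $\mu$ is small.
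\item What happens at $a=1$? Our constants are not uniform as $a\to1$.
\end{itemize}

\subsection{Outline}
In \S\ref{sec:tools} we collect tools, and in \S\ref{sec:Whiting} we carry out (I). Theorem \ref{thm:uniform} is proved in \S\ref{sec:inhomog} and Theorem \ref{thm:modes} in \S\ref{sec:modes}. Theorems \ref{thm:expansion} and \ref{thm:simplest} are proved in \S\ref{sec:Cauchy}. An index of notation is in \S\ref{sec:notation}.

\section{Summary of tools}\label{sec:tools}

Put $y=r-1$, so that $D=y^2-b^2$. Note that $|Zu|\lesssim|\nabla u|$ and $W-\Sigma=O(r)$. A subscript on $\|\cdot\|$ restricts the domain of integration.

Elements of $C_{\mathrm c}^\infty(X)$ need not vanish at $r_+$. They are dense in $\cX$ for the graph norm, by Friedrichs' lemma with one-sided mollifiers at the boundary. So it suffices to prove a priori estimates for them. The operator $r^{-2}A$ is uniformly elliptic on $r\geq3$, so restriction maps $\cX$ boundedly to $H^2(\{r\geq4\})$.

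\subsection{Energy estimates}

Write $\pa=(\pa_t,\nabla)$. The energy identity for a stationary timelike vector field shows that the forward Cauchy problem is well-posed in $H^1\times L^2$, with bound $Ce^{Ct}$. We also use the following consequence of \cite[Thm.\ 3.1]{DRSR}.

\begin{theorem}[Dafermos--Rodnianski--Shlapentokh-Rothman]\label{thm:DRSR}
Let $0\leq a<1$. There is a compact interval $I\subset(r_+,\infty)$ such that, for every $\delta>0$, solutions of $\square w=0$ with data in $C_{\mathrm c}^\infty(X)$ satisfy
\[
\sup_{t\geq0}\|\pa w(t)\|^2+\int_0^\infty\Big(\|r^{-\frac32-\delta}w\|^2+\|r^{-\frac12-\delta}\pa w\|^2_{r\notin I}\Big)\dd t\leq C_\delta\|\pa w(0)\|^2 .
\]
\end{theorem}

The time function in \cite{DRSR} differs from ours by a bounded function of $r$, and the finite-time energy estimate passes from one foliation to the other. We fix $\delta=1/20$.

\subsection{Separation of variables}\label{subsec:sep}

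Suppose that $\mu^2-\omega^2\notin(-\infty,0]$, as is the case when $\Im\omega>0$. For $m\in\mathbb Z$, define
\begin{equation}\label{eq:params}
k=\sqrt{\mu^2-\omega^2}\ \ (\Re k>0),\qquad \nu=\frac{\mu^2}k-2k,\qquad K=2\omega r-am,\qquad \beta=am-2r_+\omega .
\end{equation}
Let $S$ be a normalized function on $\bbS^2$ with $\pa_\phi S=imS$ and $(\triangle_{\bbS}+a^2k^2\cos^2\theta)S=\lambda S$. Then
\begin{equation}\label{eq:lambda}
\lambda=\|\nabla_{\bbS}S\|_{L^2(\bbS^2)}^2+a^2k^2\|S\cos\theta\|_{L^2(\bbS^2)}^2 .
\end{equation}
By \eqref{eq:BL}, $P_\mu(\omega)(f(r)S)=0$ if and only if $R=e^{i\beta L}f$ solves
\begin{equation}\label{eq:radial}
(DR')'=\cU R,\qquad
\begin{aligned}[t]
\cU&=\lambda+k^2r^2-2\omega^2r-K^2/D\\
&=\lambda+k^2y^2-2k\nu y+k^2-2\omega^2-K^2/D .
\end{aligned}
\end{equation}
The Wronskian $\cW(R_1,R_2)=D(R_1R_2'-R_1'R_2)$ of two solutions is constant.

The equation for $f$ has a regular singular point at $r_+$, with exponents $0$ and $-i\beta/b$. The real part of the latter is $-2r_+\Im\omega/b$. So if $\Im\omega>0$, or if $|\omega|$ is small, there is a unique analytic solution $f_{\mathrm h}$ with $f_{\mathrm h}(r_+)=1$. Put $\Rh=e^{i\beta L}f_{\mathrm h}$. When $\Im\omega>0$, only multiples of $f_{\mathrm h}$ are bounded at $r_+$, and $\Rh,D\Rh'\to0$ there.

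Infinity is an irregular singular point of rank one. By \cite[Ch.\ 7, \S2]{Olv}, there are solutions on the universal cover of $\{y\in\mathbb C:|y|>b\}$ with
\begin{equation}\label{eq:Jost}
\begin{aligned}
R_\infty&\sim e^{-ky}(ky)^{\nu-1}&&\text{for }|\arg(ky)|\leq\pi,\\
R_{-\infty}&\sim e^{ky}(-ky)^{-\nu-1}&&\text{for }|\arg(-ky)|\leq\pi ,
\end{aligned}
\end{equation}
and these asymptotics can be differentiated. The solutions are constructed by Volterra iteration in the variable $ky$. They therefore depend holomorphically on the coefficients of the equation in that variable, and \eqref{eq:Jost} is locally uniform in those coefficients.

\begin{lemma}\label{lem:sep}
If there is a growing mode of frequency $\omega$, then $\cW(\Rh,R_\infty)=0$ for some $(m,\lambda)$. If all the angular eigenvalues are algebraically simple for each $m$, then every growing mode is an $L^2$-convergent sum of multiples of the corresponding functions $f_{\mathrm h}S$.
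\end{lemma}

\begin{proof}
For fixed $m$, the angular operator is a bounded perturbation of a self-adjoint operator whose eigenvalues $\ell(\ell+1)$, $\ell\geq|m|$, are simple and have gaps tending to infinity. Its Riesz projections thus have finite rank and sum strongly to the identity \cite[\S V.4.5]{Kat}. These projections, and the associated nilpotents, have smooth kernels and commute with $P_\mu(\omega)$. Applying them to a growing mode gives a nonzero separated solution $fS\in H^1$. Then $f$ is bounded at $r_+$ and does not grow exponentially, so $e^{i\beta L}f$ is a multiple of both $\Rh$ and $R_\infty$.
\end{proof}

\subsection{A multiplier identity}

Let $u$ be smooth, and let $h(r)$ and $g(r)$ be real, with $h$ smooth and $g$ Lipschitz. Define
\[
\cL(r)=\int_{\bbS^2}\Big(hD\Re(u_r\bar u)-\tfrac12Dh'|u|^2+\tfrac12g\big(|\nabla_{\bbS}u|^2-D|u_r|^2\big)\Big).
\]
Differentiate and integrate by parts on the sphere, using $\Re\int_{\bbS^2}u_{r\phi}\bar u_r=0$. This gives
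\begin{equation}\label{eq:mult}
\cL'=\cB+\Re\int_{\bbS^2}Au\,\overline{(hu-gu_r)},
\end{equation}
where
\[
\cB=\int_{\bbS^2}\Big(\big(hD+yg-\tfrac12Dg'\big)|u_r|^2+2ah\Re(u_r\bar u_\phi)+\big(h+\tfrac12g'\big)|\nabla_{\bbS}u|^2-\tfrac12(Dh')'|u|^2\Big).
\]
Note that $\cL(r_+)=\frac12g(r_+)\int_{\bbS^2}|\nabla_{\bbS}u|^2$.

\begin{lemma}\label{lem:positive}
Let $g=\max(N-r,0)/200$, with $N=N(a)$ large. Suppose either that $h=1$, or that $h=(1+r/N)^{-5/2}$ and $u$ has mean zero on each sphere. Then $\cB\gtrsim hr^2\int_{\bbS^2}|\nabla u|^2$.
\end{lemma}

\begin{proof}
Choose $N$ so that $D+bg\geq128$ for $r\geq r_+$. The coefficient of $|u_r|^2$ is at least $h(D+bg)$. Since $h>1/6$ on the support of $g$, we have $|g'|/2\leq h/32$. In the second case, with $z=y/(N+r)\in(0,1)$,
\[
(Dh')'\leq h\big(\tfrac{35}4z^2-5z\big)\leq\tfrac{15}4h,\qquad \int_{\bbS^2}|u|^2\leq\frac12\int_{\bbS^2}|\nabla_{\bbS}u|^2 .
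\]
So in both cases the last two terms of $\cB$ contribute at least $\frac h{32}\int|\nabla_{\bbS}u|^2$. Finally, $2a|u_ru_\phi|\leq64|u_r|^2+\frac1{64}|\nabla_{\bbS}u|^2$.
\end{proof}

The next estimate expresses the flatness of low-frequency solutions near the hole.

\begin{lemma}\label{lem:near}
There is $s_0\in(0,1/3)$ such that, if $0<s=|\sigma|+\mu\leq s_0$ and $u\in\cX$, then
\[
\|r^{-5/4}\nabla u\|_{r\leq1/s}\lesssim\|P_\mu(\sigma)u\|+s^{5/4}\big\||\nabla u|+r^{-1}|u|\big\|_{r\leq2/s}.
\]
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{eq:zero}
\|r^{-5/4}\nabla u\|\lesssim\|r^{-9/4}Au\|,\qquad u\in C_{\mathrm c}^\infty(X).
\end{equation}
The operator $A$ commutes with taking spherical means, so we may treat mean-zero and radial functions separately. For mean-zero $u$, integrate \eqref{eq:mult} with the second choice in Lemma \ref{lem:positive}. Since $\cL(r_+)\geq0$, the Cauchy--Schwarz inequality and the Poincar\'e inequality on $\bbS^2$ give \eqref{eq:zero}. For radial $u$ we have $Du'=\int_{r_+}^rAu$, and so
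\[
r^{-1/4}|u'(r)|\lesssim\frac1{r-r_+}\int_{r_+}^r\tilde r^{-5/4}|Au(\tilde r)|\dd\tilde r .
\]
Hardy's inequality then gives \eqref{eq:zero}.

Now let $\chi=\chi_0(sr)$, where $\chi_0=1$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$. Then
\[
|r^{-2}A(\chi u)|\lesssim|P_\mu(\sigma)u|+sr^{-2}|\nabla(\chi u)|+s|\nabla u|1_{1\leq sr\leq2}+s^2|u|1_{sr\leq2}.
\]
Insert this into \eqref{eq:zero}. The second term is absorbed for small $s$. For the last term, use $s^2r^{-1/4}\lesssim s^{5/4}r^{-1}$ on $sr\leq2$.
\end{proof}

\section{Mode stability above twice the rest energy}\label{sec:Whiting}

\begin{proposition}\label{prop:Whiting}
Let $0\leq a<1$ and $\mu\geq0$. There is no growing mode with $|\omega|\geq2\mu$.
\end{proposition}

For $\mu=0$ this is Whiting's theorem. It was remarked in \cite[\S1.3]{SR1} that real modes with $|\omega|>\mu$ can be ruled out as in the massless case.

\begin{proof}
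Suppose that there is such a mode. After conjugating, we may assume $0<\arg\omega\leq\pi/2$. Let $\kappa=ik$, so that $\kappa^2=\omega^2-\mu^2$ and $0<\arg\kappa\leq\pi/2$. With $\vartheta=2\arg\omega$ and $\epsilon=\mu^2/|\omega|^2\leq1/4$,
\[
2\arg\kappa-\vartheta=\arg(1-\epsilon e^{-i\vartheta})=\arctan\frac{\epsilon\sin\vartheta}{1-\epsilon\cos\vartheta}\in[0,\vartheta/3].
\]
Hence $\arg\omega\leq\arg\kappa\leq\frac43\arg\omega$, and therefore
\begin{equation}\label{eq:args}
\Im(\omega^j\kappa^{1-j})\geq0,\qquad j=0,1,2,3,4 .
\end{equation}

By Lemma \ref{lem:sep}, $\Rh$ decays exponentially for some $(m,\lambda)$. Let $\Theta'=K/D$. Put $q=e^{-i\Theta}\Rh$ for $y>b$, and $q=0$ for $y\leq b$. Near $y=b$, the function $q$ is $(y-b)^{i\beta/b}$ times an analytic function, and $\Re(i\beta/b)>0$. So $q$ and $Dq'$ tend to $0$ there. It follows that the equation
\[
(Dq')'+i(K\pa_y+\pa_yK)q+(\kappa^2r^2+2\omega^2r-\lambda)q=0,
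\]
which is \eqref{eq:radial} for $y>b$, holds on all of $\R$ in the sense of distributions.

The function $\hat q(p)=\int e^{ipy}q(y)\dd y$ is holomorphic in $\Im p>0$. It and its derivatives are $O(e^{-b\Im p})$. Under this transform, $\pa_y$ becomes $-ip$ and $y$ becomes $-i\pa_p$. Since $K=2\omega y+2\omega-am$, we obtain
\[
\big((p^2-\kappa^2)\hat q'\big)'-i(J\pa_p+\pa_pJ)\hat q+\big(b^2p^2+(4\omega-2am)p+\kappa^2+2\omega^2-\lambda\big)\hat q=0,
\]
where $J=\kappa^2+\omega^2+2\omega p$. Restrict to $p=\kappa z$ with $z>1$, and write $\hat q=e^{i\Xi}U$, where $\mathrm d\Xi/\mathrm dp=J/(p^2-\kappa^2)$. The equation becomes $\pa_z(z^2-1)\pa_zU+VU=0$, with
\[
V=\frac{(\kappa+\omega^2/\kappa+2\omega z)^2}{z^2-1}+b^2\kappa^2z^2+4\omega\kappa z+\kappa^2+2\omega^2-2am\kappa z-\lambda .
\]
Both $U$ and $U'$ decay exponentially as $z\to\infty$. Near $z=1$, the function $U$ is $(z-1)^\eta$ times an analytic function, where $\eta=-\frac i2(\kappa+2\omega+\omega^2/\kappa)$. By \eqref{eq:args}, $\Re\eta>0$. We can therefore multiply by $\bar U/\kappa$ and integrate by parts with no boundary terms:
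\[
\int_1^\infty\Big(\frac{\Im\kappa}{|\kappa|^2}(z^2-1)|U'|^2+\Im\Big(\frac V\kappa\Big)|U|^2\Big)\dd z=0 .
\]
In $V/\kappa$, the term $-2amz$ is real, and $\Im(-\lambda/\kappa)\geq0$ by \eqref{eq:lambda}. The rest is a combination of the five monomials in \eqref{eq:args} with nonnegative coefficients. So $U'=0$, and hence $U=0$. By analyticity $\hat q=0$, so $\Rh=0$, which is a contradiction.
\end{proof}

\section{Estimates for the inhomogeneous problem}\label{sec:inhomog}

Write $\hat u(\sigma)=\int_0^\infty e^{i\sigma t}u(t)\dd t$. If $Pu=0$ with data $(u_0,u_1)$, then, for large $\Im\sigma$,
\begin{equation}\label{eq:Laplace}
P_\mu(\sigma)\hat u(\sigma)=r^{-2}\big(Zu_0+i\sigma Wu_0-Wu_1\big).
\end{equation}

\subsection{Warm-up: the massless resolvent}

\begin{lemma}\label{lem:massless}
For $\Im\kappa>0$, the operator $P_0(\kappa)$ has a holomorphic inverse $G_0(\kappa):L^2\to\cX$. If $F=P_0(\kappa)u$, then
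\begin{gather}
\|\nabla u\|+|\kappa|\|u\|\lesssim(\Im\kappa)^{-1}\|F\|,\label{eq:E0}\\
\|r^{-\frac32-\delta}u\|+\langle\kappa\rangle^{-1}\|r^{-\frac12-\delta}(\nabla u,\kappa u)\|\lesssim(\Im\kappa)^{-1/2}\|F\| .\label{eq:LE0}
\end{gather}
\end{lemma}

\begin{proof}
For $F\in C_{\mathrm c}^\infty(X)$, solve $\square w=0$ with data $(0,-r^2F/W)$, and put $G_0(\kappa)F=\hat w(\kappa)$. By \eqref{eq:Laplace} and Theorem \ref{thm:DRSR}, this extends to a holomorphic right inverse satisfying \eqref{eq:E0}. It is a two-sided inverse by Proposition \ref{prop:Whiting}. The Cauchy--Schwarz inequality in $t$ gives
\begin{equation}\label{eq:LEdeg}
\|r^{-\frac32-\delta}u\|^2+\|r^{-\frac12-\delta}(\nabla u,\kappa u)\|^2_{r\notin I}\lesssim\|F\|^2/\Im\kappa .
\end{equation}

It remains to bound $\|\nabla u\|_{r\in I}$, and we may take $u\in C_{\mathrm c}^\infty(X)$. Integrate \eqref{eq:mult} with $h=0$ and $g=\chi y$, where $\chi\in C_{\mathrm c}^\infty((r_+,\infty))$ equals $1$ on $I$. On $I$ we have $\cB\gtrsim\int_{\bbS^2}|\nabla u|^2$, and off $I$ the term $\cB$ is controlled by \eqref{eq:LEdeg}. So we need to estimate
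\[
\Re\int\!\!\int_{\bbS^2}g\,\big(r^2F+i\kappa Zu-\kappa^2Wu\big)\,\bar u_r\dd r .
\]
By \eqref{eq:E0}, the term with $F$ is $O(\|F\|^2/\Im\kappa)$. So is the error made by replacing $\kappa$ with $\Re\kappa$. After that replacement, the $\pa_r$ part of $Z$ contributes zero. In the other two terms, $i\pa_\phi$ and $W$ are symmetric on $\bbS^2$, so an integration by parts in $r$ bounds them by
\[
C|\kappa|\|u\|_{\operatorname{supp}\chi}\|\nabla u\|_{\operatorname{supp}\chi}+C|\kappa|^2\|u\|^2_{\operatorname{supp}\chi}.
\]
Young's inequality and \eqref{eq:LEdeg} now give $\|\nabla u\|^2_{r\in I}\lesssim\langle\kappa\rangle^2\|F\|^2/\Im\kappa$.
\end{proof}

\subsection{The massive resolvent}

For $\Im\sigma>0$, let $\kappa=(\sigma^2-\mu^2)^{1/2}$ with $\Im\kappa>0$. This is holomorphic in $\sigma$. From $2(\Im\kappa)^2=|\kappa^2|-\Re\kappa^2$ we get $\Im\kappa\geq\Im\sigma$. The reason for this choice is that
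\begin{equation}\label{eq:difference}
P_\mu(\sigma)-P_0(\kappa)=r^{-2}\big(\mu^2(W-\Sigma)-i(\sigma-\kappa)Z\big)
\end{equation}
has coefficients that decay at infinity.

\begin{proposition}\label{prop:mero}
For every $\mu>0$, the inverse $G_\mu(\sigma)=P_\mu(\sigma)^{-1}:L^2\to\cX$ is meromorphic in $\Im\sigma>0$. Its poles are exactly the frequencies of growing modes. If $|\sigma|\Im\sigma\geq C\mu^2$, then
\begin{equation}\label{eq:high}
\|\nabla G_\mu(\sigma)F\|+|\sigma|\|G_\mu(\sigma)F\|\lesssim\|F\|/\Im\sigma .
\end{equation}
\end{proposition}

\begin{proof}
Take smooth radial cutoffs $\chi_1,\chi_2$. Let $\chi_1$ have compact support and equal $1$ on $r\leq5$. Let $\chi_2$ be supported in $r\geq4$ and equal $1$ on $r\geq5$. Put
\[
\mathcal Q(\sigma)=\chi_1G_0(\sigma)1_{r\leq5}+\chi_2G_0(\kappa)1_{r>5}.
\]
Then $P_\mu(\sigma)\mathcal Q=1+\mathcal K$, where
\begin{align*}
\mathcal K={}&\big([P_\mu(\sigma),\chi_1]-\mu^2r^{-2}\Sigma\chi_1\big)G_0(\sigma)1_{r\leq5}\\
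&+\big([P_\mu(\sigma),\chi_2]+\chi_2(P_\mu(\sigma)-P_0(\kappa))\big)G_0(\kappa)1_{r>5}.
\end{align*}
The operators in parentheses have order at most one and decaying coefficients. Their first-order parts are supported in $r\geq4$, where elements of $\cX$ lie in $H^2$. So $\mathcal K$ is compact on $L^2$. By \eqref{eq:E0}, $\|\mathcal K\|\to0$ as $\sigma\to i\infty$. The analytic Fredholm theorem gives a meromorphic right inverse $G_\mu=\mathcal Q(1+\mathcal K)^{-1}$.

This is also a left inverse for $|\sigma|\geq2\mu$, by Proposition \ref{prop:Whiting}, and hence everywhere by analytic continuation. So there is no growing mode at a regular point. At a pole, the leading Laurent coefficient maps into the kernel of $P_\mu$.

Finally, $\|\mu^2r^{-2}\Sigma G_0(\sigma)\|_{L^2\to L^2}\lesssim\mu^2/(|\sigma|\Im\sigma)$ by \eqref{eq:E0}. A Neumann series gives \eqref{eq:high}.
\end{proof}

\subsection{The uniform estimate}

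\begin{proof}[Proof of Theorem \ref{thm:uniform}]
By Proposition \ref{prop:mero} and density, it suffices to prove the inequality for $u\in C_{\mathrm c}^\infty(X)$. Write
\[
\gamma=\Im\sigma\geq\mu^3,\qquad s=|\sigma|+\mu,\qquad F=P_\mu(\sigma)u,\qquad \|u\|_E=\|\nabla u\|+s\|u\|.
\]

\emph{Case 1: $|\sigma|\geq\mu^{9/10}$.} Here $|\kappa|\simeq s$ and $|\sigma-\kappa|\lesssim\mu^2/|\kappa|$. Put $F_0=P_0(\kappa)u$. By \eqref{eq:difference},
\[
\|F_0\|\leq\|F\|+C\mu^2\mathcal N,\qquad \mathcal N=\|r^{-1}u\|+|\kappa|^{-1}\|r^{-2}\nabla u\| .
\]
If $|\kappa|\geq s_0$, then \eqref{eq:LE0} gives $\mathcal N\lesssim\gamma^{-1/2}\|F_0\|$. If $|\kappa|\leq s_0$, split the norms at $r=1/|\kappa|$. From \eqref{eq:LE0},
\[
\|r^{-1}u\|\lesssim|\kappa|^{-\frac12-\delta}\gamma^{-1/2}\|F_0\| .
\]
From \eqref{eq:LE0} and Lemma \ref{lem:near}, applied to $P_0(\kappa)$,
\[
\|r^{-5/4}\nabla u\|\lesssim\big(1+|\kappa|^{\frac34-\delta}\gamma^{-1/2}\big)\|F_0\|\lesssim|\kappa|^{1/2}\gamma^{-1/2}\|F_0\|,
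\]
where we used $\gamma\leq|\kappa|$. So in either event
\[
\mu^2\mathcal N\lesssim\mu^{2-\frac32-\frac9{10}(\frac12+\delta)}\|F_0\|=\mu^{1/200}\|F_0\| .
\]
For small $\mu$ we get $\|F_0\|\leq2\|F\|$, and \eqref{eq:E0} completes this case.

\emph{Case 2: $|\sigma|\leq\mu^{9/10}$.} In the next two displays, integrals are taken with respect to $\mathrm dr$ and the measure on $\bbS^2$. Let $\mathcal J=\iint u_r\bar u_\phi$. Integration by parts gives
\begin{align*}
\Im\big(\bar\sigma\langle F,u\rangle\big)={}&\gamma\iint\Big(D|u_r|^2+2a\Re(u_r\bar u_\phi)+|\nabla_{\bbS}u|^2+(|\sigma|^2W+\mu^2\Sigma)|u|^2\Big)\\
&+2r_+|\sigma|^2\int_{r=r_+}|u|^2-2a\Re\sigma\,\Im\mathcal J .
\end{align*}
The first integral is at least $C^{-1}\|u\|_E^2-C\|\nabla u\|^2_{r\leq3}$. Next, $2\Im\int_{\bbS^2}u_r\bar u_\phi$ is the $r$-derivative of $\Im\int_{\bbS^2}u\bar u_\phi$. So, for each $r'\in[2,3]$,
\[
\Im\mathcal J=\Im\iint_{r\leq r'}u_r\bar u_\phi-\frac12\Im\int_{r=r'}u\bar u_\phi .
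\]
Fourier expansion in $\phi$ shows that $|\int_{\bbS^2}u\bar u_\phi|\leq\int_{\bbS^2}|u_\phi|^2$. Averaging in $r'$, we get $|\Im\mathcal J|\lesssim\|\nabla u\|^2_{r\leq3}$. By Lemma \ref{lem:near} and Hardy's inequality,
\[
\gamma\|u\|_E^2\lesssim\|F\|\|u\|_E+s\|\nabla u\|^2_{r\leq3}\lesssim\|F\|\|u\|_E+s\|F\|^2+s^{7/2}\|u\|_E^2 .
\]
The last term is absorbed, since $s^{7/2}\lesssim\mu^{63/20}\leq\mu^{3/20}\gamma$. As $s\leq1/\gamma$, we conclude that $\|u\|_E\lesssim\|F\|/\gamma$.
\end{proof}

\section{Asymptotics for the growing modes}\label{sec:modes}

In this section $0<a<1$, $\mu$ is small, $|\omega|\leq2\mu$ and $\Re k>0$. We allow either sign of $\Im\omega$. Then $|k|^2\leq5\mu^2$ and $|k\nu|\leq9\mu^2$. For each $m$, the angular operator has simple eigenvalues $\lambda=\lambda_{\ell m}$, $\ell\geq|m|$, with
\[
|\lambda-\Lambda|\leq|k|^2,\qquad\Lambda=\ell(\ell+1).
\]
They and their projections $\Pi_{\ell m}$ are holomorphic in $k^2$. By \eqref{eq:lambda}, $\|\nabla_{\bbS}S\|^2_{L^2(\bbS^2)}=\Lambda+O(\mu^2)$. Put $\cW_{\ell m}=\cW(\Rh,R_\infty)$.

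\subsection{Two flux identities}

Suppose that $\cW_{\ell m}=0$, and let $\Psi=f_{\mathrm h}S$. The imaginary part of $\langle P_\mu(\omega)\Psi,\Psi\rangle=0$ is
\begin{equation}\label{eq:flux}
\Im\omega\,\Big(2\Re\omega\int_Xr^{-2}W|\Psi|^2\dd x+\Im\int_Xr^{-2}(Z\Psi)\bar\Psi\dd x\Big)=am-2r_+\Re\omega .
\end{equation}
Suppose in addition that $\Im\omega>0$ and $\Re\omega\geq0$. Then \eqref{eq:radial} and \eqref{eq:lambda} give
\begin{equation}\label{eq:flux2}
\Im(D\Rh'\overline{\Rh})(y)=\int_y^\infty(-\Im\cU)|\Rh|^2,\qquad -\Im\cU\geq\Im\omega\Big(2r^2\Re\omega-\frac{4amr}D\Big).
\end{equation}

In particular, \emph{no growing mode has $m=0$}. Indeed, we may assume $\Re\omega\geq0$. If $\Re\omega>0$, let $y\to b$ in \eqref{eq:flux2} to get a contradiction. If $\Re\omega=0$, then $\cU>0$, which contradicts $\int(D|\Rh'|^2+\cU|\Rh|^2)=0$. From now on we assume $\ell\geq1$.

\subsection{The uniform Bohr rule}

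\begin{proposition}\label{prop:Bohr}
There are $\mu_0,C>0$, depending only on $a$, such that the following holds. Let $0<\mu\leq\mu_0$, $|\omega|\leq2\mu$, $\Re k>0$ and $\ell\geq\max(1,|m|)$. If $\cW_{\ell m}=0$, then $|\nu-n|\leq C\mu$ for some integer $n\geq1$.
\end{proposition}

\begin{proof}
All constants in this proof are independent of $\ell,m,\omega,\mu$. For complex $|y|\geq2$,
\begin{equation}\label{eq:Ufar}
\cU=\Lambda+k^2y^2-2k\nu y+O(\mu^2+\ell^2|y|^{-2}).
\end{equation}
Given a solution $R$, put $Q=DR'/y$, so that
\begin{equation}\label{eq:RQ}
y\pa_yR=(y^2/D)Q,\qquad y\pa_yQ=\cU R-Q .
\end{equation}
Define $\bv=(v_1,v_2)$ by $R=v_1+v_2$ and $Q=\ell v_1-(\ell+1)v_2$. Then
\begin{equation}\label{eq:system}
y\pa_y\bv=\begin{pmatrix}\ell&0\\0&-\ell-1\end{pmatrix}\bv+\mathsf E\bv,\qquad|\mathsf E|\lesssim\frac\ell{|y|^2}+\frac{|k|^2|y|^2+\mu^2|y|}\ell .
\end{equation}
Set $y_1=(\ell/\mu)^{1/2}$. On the annulus $y_1/e\leq|y|\leq ey_1$ we have $|\mathsf E|\lesssim\mu$. This has two consequences.
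\begin{enumerate}[label=(\Alph*)]
\item Along the circle $|y|=y_1$, transport through an angle $\vartheta$ with $|\vartheta|\leq2\pi$ is given by $\operatorname{diag}(e^{i\ell\vartheta},e^{-i(\ell+1)\vartheta})+O(\mu)$. This follows from Gr\"onwall's inequality, because the unperturbed transport is unitary.
\item On any ray, if $|v_2|\leq2|v_1|$ at $|y|=y_1/e$, then $|v_2|\leq\frac12|v_1|$ at $|y|=y_1$. Indeed, $\eta=v_2/v_1$ satisfies $y\pa_y\eta=-(2\ell+1)\eta+O(\mu)$ as long as $|\eta|\leq3$. In the same way, if $|v_1|\leq2|v_2|$ at $|y|=ey_1$, then $|v_1|\leq\frac12|v_2|$ at $|y|=y_1$.
\end{enumerate}
With $\zeta=Q/R$, we have $v_2/v_1=(\ell-\zeta)/(\ell+1+\zeta)$. So $\Re\zeta\geq-\frac12$ implies $|v_2|\leq|v_1|$, and $\Re\zeta\leq0$ implies $|v_1|\leq2|v_2|$.

\emph{Step 1: the horizon solution.} Apply \eqref{eq:mult} to $u=f_{\mathrm h}S$, with $h=1$ and $g$ as in Lemma \ref{lem:positive}. The equation gives $|Au|\lesssim\mu|\nabla u|+\mu^2r^2|u|$. For $y\leq y_1$ we have $\mu^2r^2\lesssim\mu\ell$. So, with norms in $L^2(\bbS^2)$,
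\[
\ell\|u\|\lesssim\|r\nabla u\|,\qquad\|Au\|\lesssim\mu\|r\nabla u\|,\qquad\|u-gu_r\|\lesssim\|r\nabla u\| .
\]
Thus $\cL'\geq0$ for $y\leq y_1$, if $\mu_0$ is small. Also $\cL(r_+)>0$. At $y=y_1/e$, where $g=0$, this says that $\Re(f_{\mathrm h}'\overline{f_{\mathrm h}})>0$. Since $\Rh'/\Rh=f_{\mathrm h}'/f_{\mathrm h}+i\beta/D$ and $\Im\beta=O(\mu)$, we get $\Re\zeta\geq-\frac12$ there. By (B),
\begin{equation}\label{eq:cone}
|v_2|\leq\tfrac12|v_1|\quad\text{for }\Rh\text{ at }y=y_1 .
\end{equation}

\emph{Step 2: the decaying solutions.} Consider $R_\infty$ on the ray $ky>0$ if $\Re\nu\leq\frac12$, and $R_{-\infty}$ on the ray $ky<0$ if $\Re\nu>\frac12$. In both cases $\Re(k^2y^2-2k\nu y)\geq-\frac14$. Hence $\Re\cU>0$ for $|y|\geq y_1$, by \eqref{eq:Ufar}. By \eqref{eq:RQ},
\[
\pa_{|y|}\big(|y|\Re(Q\bar R)\big)=\Re\cU\,|R|^2+\Re(y^2/D)|Q|^2>0 .
\]
The solution decays exponentially along the ray, so $\Re\zeta<0$. By (B), it satisfies $|v_1|\leq\frac12|v_2|$ at the point where the ray meets the circle.

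Now assume that $\Rh$ is a multiple of $R_\infty$. If $\Re\nu\leq\frac12$, then Step 2 contradicts \eqref{eq:cone} and (A). So $\Re\nu>\frac12$.

\emph{Step 3: monodromy.} Continue $R_{-\infty}$ from the ray $ky<0$ to the positive real axis, once in each direction around the origin. We obtain two solutions $R^\pm$, corresponding to $-ky=e^{\mp i\pi}ky$. Evaluating Wronskians at infinity along $\arg(ky)=\pm\pi/2$ by means of \eqref{eq:Jost}, we find $\cW(R_\infty,R^\pm)=-2k^{-1}e^{\pm i\pi\nu}$. Therefore
\begin{equation}\label{eq:monodromy}
e^{2\pi i\nu}=\frac{\cW(\Rh,R^+)}{\cW(\Rh,R^-)}=\frac{\det(\bv_{\mathrm h},\bv^+)}{\det(\bv_{\mathrm h},\bv^-)},
\end{equation}
where $\bv_{\mathrm h},\bv^\pm$ are the vectors of $\Rh,R^\pm$ at $y=y_1$.

Rescale so that $\bv_{\mathrm h}$ has length one, and so does the vector of $R_{-\infty}$ at the point where its ray meets the circle. The two transport angles differ by $2\pi$, and $\ell$ is an integer. So (A) and Step 2 give $\bv^\pm=\mathbf w+O(\mu)$, for a single unit vector $\mathbf w$ with $|w_1|\leq\frac12|w_2|$. By \eqref{eq:cone}, $|\det(\bv_{\mathrm h},\mathbf w)|\geq3/5$. Thus \eqref{eq:monodromy} gives $e^{2\pi i\nu}=1+O(\mu)$. Together with $\Re\nu>\frac12$, this proves the proposition.
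\end{proof}

\subsection{Counting the modes}\label{subsec:count}

Let $\bbD_n=\{|\nu-n|\leq1/4\}$ for $n\geq1$. For $\nu\in\bbD_n$, the equation $2k^2+\nu k=\mu^2$ has exactly one root with $|k|^2\leq5\mu^2$. It is $k=\mu^2\nu^{-1}(1+O(\mu^2))$, and it has $\Re k>0$. Put $\omega=\mu(1-k^2/\mu^2)^{1/2}$. We use $\nu$ in place of $\omega$ as a holomorphic coordinate. By Proposition \ref{prop:Bohr}, every zero of $\cW_{\ell m}$ with $\Re\omega\geq0$ is of this form, and none lies on a circle $\pa\bbD_n$, once $C\mu_0<1/4$.

Let $\xi=\mu^2y$. Let $F_{\nu\ell}$ be the solution of
\begin{equation}\label{eq:Coulomb}
(\xi^2F')'=(\Lambda+\nu^{-2}\xi^2-2\xi)F
\end{equation}
with $F\sim\xi^\ell$ at $0$, namely $F_{\nu\ell}=\xi^\ell e^{-\xi/\nu}\,{}_1F_1(\ell+1-\nu;2\ell+2;2\xi/\nu)$. We also allow $\nu=\infty$. The function $F_{\infty\ell}$ is a multiple of $\xi^{-1/2}J_{2\ell+1}(\sqrt{8\xi})$, which is not in $L^2(\xi^2\mathrm d\xi)$.

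\begin{lemma}\label{lem:matching}
Fix $\ell,m$. Let $\mu\to0$, and let $\nu\in\bigcup_n\bbD_n$ tend to a limit $\nu_*$, possibly $\infty$. Then
\[
\mu^{2\ell}\Rh\to BF_{\nu_*\ell}\quad\text{in }C^1_{\mathrm{loc}}((0,\infty)_\xi),\qquad B=\frac{(2\ell)!}{2^\ell\,\ell!\prod_{j=1}^\ell(jb+iam)} .
\]
Moreover, $|f_{\mathrm h}|+r|f_{\mathrm h}'|\lesssim r^\ell$ on bounded sets of $\xi$.
\end{lemma}

\begin{proof}
On compact subsets of $[r_+,\infty)$, the function $f_{\mathrm h}$ converges in $C^1$ to the analytic solution of $(Df')'+2iamf'=\Lambda f$ with $f(r_+)=1$. That solution is
\[
{}_2F_1\Big(-\ell,\ell+1;1+\frac{iam}b;-\frac{r-r_+}{2b}\Big),
\]
a polynomial with leading term $Br^\ell$. Let $\tilde\bv=y^{-\ell}\bv$, with $\bv$ the vector of $\Rh$. It follows that
\[
\lim_{Y\to\infty}\lim_{\mu\to0}\tilde\bv(Y)=(B,0).
\]

Since $|k|\leq2\mu^2$, we have $|\mathsf E|\lesssim y^{-2}+\xi+\xi^2$ in \eqref{eq:system}. The unperturbed outward evolution of $\tilde\bv$ is a contraction. By Gr\"onwall's inequality, $\tilde\bv$ is therefore uniformly bounded for $y\geq2$ and $\xi$ bounded, which proves the last assertion. By Duhamel's formula, for $y\geq Y\geq2$ and $\xi\leq1$,
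\[
\tilde\bv(y)=\operatorname{diag}\big(1,(Y/y)^{2\ell+1}\big)\tilde\bv(Y)+O(Y^{-2}+\xi).
\]
In the variable $\xi$, equation \eqref{eq:radial} converges to \eqref{eq:Coulomb} locally on $(0,\infty)$. So $\mu^{2\ell}\Rh$ is precompact in $C^1_{\mathrm{loc}}$, and every limit solves \eqref{eq:Coulomb} with $\nu=\nu_*$. Letting $\mu\to0$ and then $Y\to\infty$ above shows that every limit is $B\xi^\ell(1+O(\xi))$. This identifies it.
\end{proof}

Now fix $n,\ell,m$, and let $\nu\in\bbD_n$. In the variable $z=ky$, equation \eqref{eq:radial} reads
\[
\pa_z(z^2-k^2b^2)\pa_zR=\Big(\lambda+z^2-2\nu z+k^2-2\omega^2-\frac{(2\omega z+k(2\omega-am))^2}{z^2-k^2b^2}\Big)R .
\]
Its coefficients are holomorphic in $(\mu,\nu)$ up to $\mu=0$. So $R_\infty$ converges to a nonzero multiple of $\xi^{-1}W_{\nu,\ell+1/2}(2\xi/\nu)$, where $W_{\nu,\ell+1/2}$ is Whittaker's function. Also $R_\infty$ and $\pa_\xi R_\infty$ are uniformly $O(e^{-\xi/2n})$ on $\xi\geq1$.

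By Lemma \ref{lem:matching} and the formula for the Wronskian of the Whittaker functions, $\mu^{2\ell+2}\cW_{\ell m}$ converges uniformly on $\bbD_n$ to a nowhere vanishing multiple of $1/\Gamma(\ell+1-\nu)$. By Hurwitz's theorem, if $\mu$ is small depending on $(n,\ell,m)$, then
\begin{equation}\label{eq:count}
\cW_{\ell m}\text{ has exactly one zero in }\bbD_n\text{ if }n>\ell,\text{ and none if }n\leq\ell ,
\end{equation}
counted with multiplicity. But $\cW_{\ell m}$ is continuous in $\mu\in(0,\mu_0]$ and never vanishes on $\pa\bbD_n$. By the argument principle, \eqref{eq:count} holds for \emph{all} $\mu\leq\mu_0$.

For $n>\ell$, let $\omega_{n\ell m}$ be the frequency at this zero, and let $\Psi_{n\ell m}=f_{\mathrm h}S$. Since $\mu^2/k=\nu+2k=n+O(\mu)$ uniformly, the inequality in Theorem \ref{thm:modes}(i) holds. For fixed indices, $\Rh$ is a multiple of $R_\infty$, so the bounds above combine to give
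\begin{equation}\label{eq:profile}
|f_{\mathrm h}|+r|f_{\mathrm h}'|\lesssim r^\ell e^{-\mu^2r/2n},\qquad \mu^{2\ell}f_{\mathrm h}\to BF_{n\ell}(\xi)\quad\text{for }\xi>0 .
\end{equation}

\subsection{Growth rates and fine structure}

We continue to fix $n,\ell,m$. We use the classical hydrogen integrals \cite[\S3]{BS}:
\begin{gather*}
\mathcal I:=\int_0^\infty F_{n\ell}^2\,\xi^2\dd\xi=\Big(\frac n2\Big)^{2\ell+3}\frac{2n\,(n-\ell-1)!\,((2\ell+1)!)^2}{(n+\ell)!},\\
\int_0^\infty F_{n\ell}^2\,\xi\dd\xi=\frac{\mathcal I}{n^2},\qquad\int_0^\infty F_{n\ell}^2\,\xi^{-1}\dd\xi=\frac{2\,\mathcal I}{n^3\ell(\ell+1)(2\ell+1)} .
\end{gather*}

\begin{proof}[Proof of Theorem \ref{thm:modes}(i) and (iii)]
By \eqref{eq:profile} and dominated convergence, the first integral in \eqref{eq:flux} is $(1+o(1))|B|^2\mathcal I\mu^{-4\ell-6}$. The second is $O(\mu^{-4\ell})$. Hence
\[
\Im\omega_{n\ell m}=(1+o(1))\frac{(am-2r_+\mu)\mu^{4\ell+5}}{2|B|^2\mathcal I},
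\]
which is \eqref{eq:Detweiler}.

We may assume that $0<2r_+\Re\omega_{n\ell m}<a$ for all indices and all $\mu\leq\mu_0$. Then the right side of \eqref{eq:flux} never vanishes, so neither does $\Im\omega_{n\ell m}$. This function is continuous in $\mu$. Its sign on $(0,\mu_0]$ is therefore the one given by \eqref{eq:Detweiler}, which completes (i).

For \eqref{eq:fine}, let $U=\mu^{2\ell+2}D^{1/2}\Rh/B$. It solves $\pa_y^2U=(\cU/D-b^2/D^2)U$. Define $\ell'$ near $\ell$ by $\ell'(\ell'+1)=\Lambda-6\mu^2$, and put $\tilde k=k/\mu^2$. Expanding the coefficient for $y\geq2$ gives
\[
\pa_\xi^2U=\Big(\tilde k^2-\frac{2\tilde k\nu}\xi+\frac{\ell'(\ell'+1)}{\xi^2}+\frac{4am\mu^3}{\xi^3}+O\big(\mu^4(\xi^{-2}+\xi^{-4})\big)\Big)U .
\]
Let $n'=n+\ell'-\ell$. The function
\[
U_0=\xi^{\ell'+1}e^{-\tilde k\xi}\,{}_1F_1(\ell+1-n;2\ell'+2;2\tilde k\xi)
\]
solves the same equation with $\nu$ replaced by $n'$ and the last two terms removed. Apply Green's identity on $\xi\geq2\mu^2$. By \eqref{eq:profile}, the boundary term is $O(\mu^{2(\ell+\ell'+1)})=O(\mu^5)$, and $\int|UU_0|(\xi^{-2}+\xi^{-4})\dd\xi=O(1)$. Thus
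\[
2\tilde k(\nu-n')\int UU_0\,\xi^{-1}\dd\xi=4am\mu^3\int UU_0\,\xi^{-3}\dd\xi+O(\mu^4).
\]
Both $U$ and $U_0$ tend to $\xi F_{n\ell}$, and $\tilde k\to1/n$. Dominated convergence gives
\[
\nu=n-\frac{6\mu^2}{2\ell+1}+\frac{4am\mu^3}{\ell(\ell+1)(2\ell+1)}+o(\mu^3).
\]
Now $\mu^2/k=\nu+2\mu^2/n+O(\mu^4)$, and substituting into $\omega=\mu(1-k^2/\mu^2)^{1/2}$ yields \eqref{eq:fine}.
\end{proof}

\subsection{Completeness and the fastest mode}

\begin{proof}[Proof of Theorem \ref{thm:modes}(ii)]
Consider a growing mode, and conjugate it if necessary so that $\Re\omega\geq0$. By Proposition \ref{prop:Whiting}, $|\omega|<2\mu$. By Lemma \ref{lem:sep}, the mode is a sum of separated ones, and each of these has $\ell\geq|m|\geq1$. By Proposition \ref{prop:Bohr} and \eqref{eq:count}, each is a multiple of some $\Psi_{n\ell m}$. The frequency determines $n$, so the sum is finite. With (i) and Proposition \ref{prop:mero}, this identifies the poles.

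To see that they are simple, let $F\in C_{\mathrm c}^\infty(\{r>r_+\})$, and let $\sigma\neq\omega$ be near a pole $\omega$. Evaluate all the separated quantities at $\sigma$, and write $\Pi_{\ell m}F=F_{\ell m}(r)S$. Variation of parameters gives
\begin{equation}\label{eq:Green}
\Pi_{\ell m}G_\mu(\sigma)F=\frac{e^{-i\beta L(r)}S}{\cW_{\ell m}}\int\Rh(r_<)R_\infty(r_>)e^{i\beta L(\tilde r)}F_{\ell m}(\tilde r)\,\tilde r^2\dd\tilde r ,
\end{equation}
where $r_<$ and $r_>$ are the smaller and the larger of $r,\tilde r$. By \eqref{eq:count}, this has at most a simple pole at $\omega$. If $G_\mu$ had a pole of higher order, its leading coefficient would be annihilated by every $\Pi_{\ell m}$, and so would vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modes}(iv)]
We need only consider $m\geq1$. For $y\geq y_1$ we have $mr/D\lesssim\mu y_1^2/y\ll\mu y^2$. So \eqref{eq:flux2} gives
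\begin{equation}\label{eq:ImU}
-\Im\cU\gtrsim\mu y^2\Im\omega\qquad\text{for }y\geq y_1,
\end{equation}
uniformly in the indices.

Suppose first that $\ell\geq2$. Let $y_2=\epsilon\ell\mu^{-2}$, where $\epsilon$ is a small constant. Since $|k|\leq2\mu^2$, we have $|\mathsf E|\leq\ell/100$ on $[y_1,y_2]$. So the cone condition \eqref{eq:cone} persists on that interval. There we have $|\Rh|\geq|v_1|/2$ and $y\pa_y\log|v_1|\geq0.98\,\ell\geq1.9$. Apply \eqref{eq:flux2} at $y_1$, where $|D\Rh'\Rh|\lesssim\ell y_1|v_1|^2$. Using $y_1/y_2\lesssim\mu^{3/2}$, we get
\[
\Im\omega_{n\ell m}\lesssim\frac{\ell y_1}{\mu y_2^3}\Big(\frac{y_1}{y_2}\Big)^{3.8}\lesssim\mu^{10},
\]
uniformly in $n,\ell,m$.

Next let $\ell=m=1$, and let $\mu\to0$ and $n\to\infty$ along any sequence. Apply \eqref{eq:flux2} at $y=2$. By Lemma \ref{lem:matching}, the left side is $O(1)$, and $\int_2^{y_1}y^{-1}|\Rh|^2\dd y\lesssim\mu^{-1}$. With \eqref{eq:ImU}, this gives
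\[
\Im\omega_{n11}\Big(\mu\int_{y_1}^\infty y^2|\Rh|^2\dd y-C\mu^{-1}\Big)\leq C .
\]
By Lemma \ref{lem:matching} with $\nu_*=\infty$ and Fatou's lemma, $\mu^{10}\int_{y_1}^\infty y^2|\Rh|^2\dd y\to\infty$. So $\Im\omega_{n11}=o(\mu^9)$ along the sequence.

Finally, for fixed $n$, \eqref{eq:Detweiler} gives $\mu^{-9}\Im\omega_{n11}\to aC_{n1}=2a(n^2-1)/9n^5$, which decreases in $n\geq2$. Any sequence with $\mu\to0$ has a subsequence of one of these three kinds. Hence
\[
\limsup_{\mu\to0}\ \sup_{(n,\ell,m)\neq(2,1,1)}\frac{\Im\omega_{n\ell m}}{\Im\omega_{211}}=\frac{C_{31}}{C_{21}}=\frac{256}{729}<\frac12 .\qedhere
\]
\end{proof}

\section{Asymptotics for the Cauchy problem}\label{sec:Cauchy}

\subsection{Expansion in growing modes}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
The statements about frequencies follow from Propositions \ref{prop:Whiting} and \ref{prop:mero}. By \eqref{eq:Laplace}, $\hat u$ continues meromorphically to $\Im\sigma>0$, with values in $\cX$. Put
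\[
u_\varepsilon=-i\sum_{\Im\omega\geq\varepsilon}\operatorname{Res}_{\sigma=\omega}\big(e^{-i\sigma t}\hat u(\sigma)\big).
\]
This has the form of the sum in the theorem. Each residue solves the equation, because $P_\mu(\sigma)\hat u(\sigma)$ is entire. The Laplace transform of $u_\varepsilon$ is the sum of the principal parts of $\hat u$ at these poles. So $\tilde u=u-u_\varepsilon$ is a finite energy solution whose transform is holomorphic near $\{\Im\sigma\geq\varepsilon\}$.

Let $w=\chi(t)\tilde u$, where $\chi$ vanishes near $t\leq0$ and equals $1$ for $t\geq1$. Then $\hat w$ is holomorphic on the same set. Also $\hat w=G_\mu\hat F$, where $F=Pw\in L^2([0,1]\times X)$. By \eqref{eq:high},
\[
\|\hat w(\sigma)\|_{H^1}+\|\sigma\hat w(\sigma)\|\leq C_\varepsilon\|\hat F(\sigma)\|
\]
outside a compact subset of $\{\Im\sigma\geq\varepsilon\}$. By the Paley--Wiener theorem, $e^{-\varepsilon t}(w,\pa_tw)\in L^2(\R;H^1\times L^2)$. The energy estimate on intervals of length one turns this into the asserted bound at each time.
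\end{proof}

\subsection{Bounded laboratory times}\label{subsec:bounded}

From here on, norms and gradients refer to $\lx$. We continue to write $r=c^2\rho$, so that $r\geq1$ on $X_c$.

\begin{proof}[Proof of Theorem \ref{thm:simplest}(a)]
Let $T=c^{-2}\pa_{\lt}$. Substituting \eqref{eq:units} into \eqref{eq:P}, we find
\[
c^4P=-c^2(T^2+1)-2\Hyd+\mathcal E,
\]
where, on $X_c$,
\begin{equation}\label{eq:error}
|\mathcal Ew|\lesssim\frac1r\Big(|\nabla^2w|+\frac{|\nabla w|+|w|}\rho\Big)+\frac{|(T^2+1)w|}\rho+\frac c{r^2}|\nabla Tw| .
\end{equation}
Since $\Hyd\geq-\frac12$, the operator $\mathsf B=(1+2\Hyd/c^2)^{1/2}$ is positive for $c\geq2$. The function
\[
u^0=\cos(c^2\lt\mathsf B)\varphi+\mathsf B^{-1}\sin(c^2\lt\mathsf B)\psi=\frac12\sum_\pm e^{\pm ic^2\lt\mathsf B}(\varphi\mp i\mathsf B^{-1}\psi)
\]
has the same data as $u$, and solves $c^2(T^2+1)u^0=-2\Hyd u^0$ on $\R^3$. As functions of $\Hyd$, we have $|c^2\mathsf B-c^2-\Hyd|\lesssim\Hyd^2/c^2$ and $|\mathsf B^{-1}-1|\lesssim|\Hyd|/c^2$. The spectral theorem and the bound $|e^{iz}-1|\leq2|z|^{1/2}$ for real $z$ give
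\begin{equation}\label{eq:u0v}
\|u^0(\lt)-v(\lt)\|_{L^2}\lesssim\langle\lt\rangle^{1/2}c^{-1}.
\end{equation}

Fix $q\in(0,\frac12)$. For $0\leq p<5/2$, the domain of $(\Hyd+1)^{p/2}$ is $H^p(\R^3)$. For $p\leq2$ this follows by interpolation. For $p>2$ it follows because multiplication by $1/\rho$ maps $H^2$ into $H^{p-2}$: near the origin, the product lies in $W^{1,p'}$ for every $p'<3/2$.

It follows that $u^0$ is bounded in $H^{2+q}$, uniformly in $\lt$ and $c$. Since $|\mathsf B-1|\leq(2|\Hyd|)^{1/2}/c$, we can also write $Tu^0=w_1+c^{-1}w_2$, with $w_1$ bounded in $H^2$ and $w_2$ bounded in $H^{1+q}$. Now use \eqref{eq:error}, together with
\[
\rho^{-1}(T^2+1)u^0=-2r^{-1}\Hyd u^0,\qquad r^{-2}\leq r^{-1}\leq c^{-2q}\rho^{-q},\qquad cr^{-2}\leq c^{-1}\rho^{-1} .
\]
Hardy's inequality $\|\rho^{-p}w\|_{L^2}\lesssim\|w\|_{H^p}$, valid for $0\leq p<3/2$, then gives
\[
\sup_{\lt\geq0}\|\mathcal Eu^0(\lt)\|_{L^2(X_c)}\lesssim c^{-2q}.
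\]

The difference $w=u-u^0$ has zero data and satisfies $c^4Pw=-\mathcal Eu^0$. By Theorem \ref{thm:uniform}, $c^{-4}G_\mu(\sigma)$ is holomorphic and uniformly bounded on $L^2$ for $\Im\sigma\geq\mu^3$. Since $\mu^3t=\lt$, the Paley--Wiener and Plancherel theorems give
\[
\|e^{-\lt}w\|_{L^2([0,\infty)\times X_c)}\lesssim\|e^{-\lt}\mathcal Eu^0\|_{L^2([0,\infty)\times X_c)}\lesssim c^{-2q}.
\]
Combine this with \eqref{eq:u0v}, and take $q$ close to $\frac12$.
\end{proof}

\subsection{Late times}

\begin{proof}[Proof of Theorem \ref{thm:simplest}(b)]
Let $\omega=\omega_{211}$ and $E_c+i\Gamma_c=c^3\omega$. Apply Theorem \ref{thm:expansion} with $\varepsilon=\frac12\Im\omega$. By Theorem \ref{thm:modes}(ii) and (iv), only the simple poles $\omega$ and $-\bar\omega$ contribute, and their kernels are spanned by $\Psi_{211}$ and its conjugate. This gives the expansion. The asymptotics of $E_c$ and $\Gamma_c$ are \eqref{eq:fine} and \eqref{eq:Detweiler}.

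As $k\to0$, we can choose $S$ to converge to $(3/8\pi)^{1/2}\sin\theta\,e^{i\phi}$. Put $\Psi_c=\mu^2\Psi_{211}/(\sqrt{24}\,B)$. By \eqref{eq:profile}, $\Psi_c$ is bounded in $H^1(X_c)$, and $\|\Psi_c-\Psi_{2p}\|_{L^2(X_c)}\to0$.

It remains to compute $\alpha_\pm$. The projection $\Pi_{11}F$ is a constant times $S\int_{\bbS^2}F\,S(\theta,-\phi)$. So, by \eqref{eq:Green}, the residue of $G_\mu$ at $\omega$ is a multiple of
\[
F\mapsto\Psi_c\int_{X_c}F\Psi_c^*\dd\lx,\qquad\Psi_c^*=e^{2i\beta L}\Psi_c(r,\theta,-\phi).
\]
The identity $G_\mu(\sigma)P_\mu(\sigma)\Psi_c=\Psi_c$ shows that the residue sends $P_\mu'(\omega)\Psi_c$ to $\Psi_c$, which fixes the multiple. The data in gravitational units are $(\varphi,\mu\psi)$. So \eqref{eq:Laplace} gives
\[
\alpha_-=\frac{\int_{X_c}r^{-2}(\omega W\varphi+i\mu W\psi-iZ\varphi)\Psi_c^*\dd\lx}{\int_{X_c}r^{-2}(2\omega W\Psi_c-iZ\Psi_c)\Psi_c^*\dd\lx}.
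\]
Divide the numerator and the denominator by $\mu$. We have $\omega/\mu\to1$, and $\mu^{-1}r^{-2}Z$ is $O(\mu)$ as a map $H^1(X_c)\to L^2(X_c)$. The functions $r^{-2}W$ and $e^{2i\beta L}$ are uniformly bounded, because $L<0$ and $\Im\omega>0$, and both tend to $1$ at each $\lx\neq0$. Hence $\Psi_c^*\to\overline{\Psi_{2p}}$ in $L^2$, and
\[
\alpha_-\to\frac12\int(\varphi+i\psi)\overline{\Psi_{2p}}\dd\lx .
\]
Applying this to $\bar u$ gives the limit of $\alpha_+$.
\end{proof}

\appendix
\section{Index of notation}\label{sec:notation}
\begin{itemize}
\item $(\lt,\lx)$ and $\rho=|\lx|$ are laboratory variables. $(t,x)$, $r=|x|$ and $y=r-1$ are gravitational variables. Also $\mu=1/c$ and $\xi=\mu^2y$.
\item $b,r_\pm,D,\Sigma,L,A,Z,W$ are defined in \S\ref{sec:intro}.
\item $P_\mu(\sigma)$ is the spectral family, $\cX$ is its domain, and $G_\mu(\sigma)$ is its inverse.
\item $k,\nu,K,\beta$ are defined in \eqref{eq:params}. Also $\kappa=ik$ and $\Lambda=\ell(\ell+1)$.
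\item $\Rh=e^{i\beta L}f_{\mathrm h}$ and $R_{\pm\infty}$ are the distinguished solutions of \eqref{eq:radial}, and $\cW_{\ell m}=\cW(\Rh,R_\infty)$.
\end{itemize}

\end{document}
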